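# Quantum groups and quantum flag manifolds converge to their classical limits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a compact, simply connected, simple Lie group. We prove that its $q$-deformation $G_q$ and all its quantum flag manifolds are compact quantum metric spaces. They depend continuously on $q\in(0,1]$ in the quantum Gromov–Hausdorff distance, with Riemannian limits at $q=1$. For every irreducible quantum flag manifold we prove that the Dolbeault–Dirac operator has compact resolvent, as had been conjectured. We show that the resulting spectral triples are metric and depend continuously on $q\in(0,1]$ in the spectral propinquity.

## 1. Introduction

Are $q$-deformed homogeneous spaces metric spaces in the sense of Connes and Rieffel, and do they converge to the manifolds they deform? Gotfredsen, Kaad and Kyed [GKK] tested this on a commutative subalgebra of the Podleś sphere. To our knowledge, the best results so far are the following.

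* **Metrics.** The Podleś sphere [AK], $SU_q(2)$ [KK], the quantum projective spaces [MK] and circle bundles over them [Ka] are compact quantum metric spaces.
* **Convergence.** Quantum Gromov–Hausdorff continuity in $q$ is known in rank one: for the Podleś sphere [AKK] and for $SU_q(2)$ [KK]. Kaad [Ka] lists as open the case of projective spaces, and also continuity in Latrémolière's spectral propinquity, even for the Podleś sphere.
* **Spectral triples.** Dirac operators with bounded commutators exist on all irreducible quantum flag manifolds [Kr, KTS]. Compactness of the resolvent is known for the Podleś sphere [DS], projective spaces [DD, DOS1] and the rank two Lagrangian Grassmannian [Ma, DOW]. In general it is a conjecture; see [DOS2], and [DG], which treats $0$-forms on quadrics.

We settle these problems in all ranks and types. In the first theorem, $L^\nabla_q(a)$ is the norm of the gradient of $a$ defined by $(\mathcal R-\mathcal R_{21}^{-1})/(q-q^{-1})$, where $\mathcal R$ is the universal $R$-matrix (§4.2).

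**Theorem A.** *Let $B_q$ be $C(G_q)$, or the C\*-algebra of any quantum flag manifold of $G$. Then $(B_q,L_q^\nabla)$ is a compact quantum metric space for every $q\in(0,1]$. It depends continuously on $q\in(0,1]$ in the quantum Gromov–Hausdorff distance. At $q=1$ it is the classical manifold, with the Riemannian distance induced by a multiple of the Killing form.*

The irreducible flag manifolds are the irreducible compact Hermitian symmetric spaces: Grassmannians, quadrics, Lagrangian and orthogonal Grassmannians, and two exceptional spaces. Let $D_q=\bar\partial+\bar\partial^*$ be the Dolbeault–Dirac operator on the quantisation of one of them, twisted by any homogeneous line bundle (§5).

**Theorem B.**

1. *$D_q$ has compact resolvent, and $(B_q,\mathcal H_q,D_q)$ is a spectral triple. For $q<1$, on the isotypic component of highest weight $\lambda$,*
$$C^{-1}q^{-(\lambda,\theta)/2}\le 1+|D_q|\le Cq^{-(\lambda,\theta)/2}.$$
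*Here $\theta$ is the highest root and $C$ is independent of $\lambda$. In particular, for $q<1$ the triple is $p$-summable for every $p>0$.*
2. *Connes' distance, defined using the full Lipschitz algebra, metrises the weak\* topology on the state space of $B_q$.*
3. *The triples depend continuously on $q\in(0,1]$ in the spectral propinquity. The underlying quantum metric spaces are continuous in the quantum Gromov–Hausdorff distance.*

There are two main new ingredients. The first is a parametrix for the simple root vectors that is uniform in $q$ (§3). It is obtained by convolving rank one kernels along a reduced word. The second is a homotopy formula for $\bar\partial$, obtained from the braiding with the adjoint representation (§6). It makes a Parthasarathy formula unnecessary.

## 2. Conventions and quoted results

Let $P_+\subset P$ be the dominant weights and the weight lattice, $\alpha_i$ the simple roots, $\rho$ the half sum of the positive roots, and $T$ the maximal torus. Short roots have squared length $2$. Put $q_i=q^{(\alpha_i,\alpha_i)/2}$ and $[x]_q=(q^x-q^{-x})/(q-q^{-1})$.

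The Hopf \*-algebra $U_q$ has the usual generators $E_i,F_i,K_\nu$ ($\nu\in P$). With $K_i=K_{\alpha_i}$,
$$\Delta E_i=E_i\otimes1+K_i\otimes E_i,\qquad E_i^*=F_iK_i,\qquad [E_i,F_j]=\delta_{ij}[H_i]_{q_i}.$$
On weight $\mu$, the elements $K_\nu$ and $H_i$ act by $q^{(\nu,\mu)}$ and $\mu_i=\langle\mu,\alpha_i^\vee\rangle$. We set $U_1=U(\mathfrak g)$. Throughout, $J$ is an interval $[q_*,1]$ with $q_*>0$.

Let $V_\lambda$ be the simple unitary module of highest weight $\lambda$. Let $\mathcal O_{q,\lambda}$ be the span of its coefficients $c_{\xi,v}=\langle\xi,\cdot\,v\rangle$. Put $\mathcal O_q=\bigoplus_\lambda\mathcal O_{q,\lambda}$, and write $\mathcal O_{q,\mathcal F}$ for the sum over a finite set $\mathcal F\subset P_+$.

The completion $A_q=C(G_q)$ is nuclear, its Haar state $h$ is faithful, and its counit $\varepsilon$ is bounded. We write $\|a\|_2=h(a^*a)^{1/2}$. The spaces $\mathcal O_{q,\lambda}$ are mutually orthogonal, and
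$$h(c_{\xi,v}^*c_{\xi',v'})=\frac{\langle v,v'\rangle\langle\xi',K_{2\rho}\xi\rangle}{\dim_qV_\lambda},\qquad \dim_qV_\lambda\ge\dim V_\lambda. \tag{1}$$
See [NT1] for general background.

**Convolution.** The linear dual of $\mathcal O_q$ is the algebra $\prod_\lambda\operatorname{End}V_\lambda$, with convolution as product and $\varepsilon=1$ as unit. It contains $U_q$ and the Banach algebra $A_q^*$. It acts on $\mathcal O_q$ by $\omega\triangleright a=(\mathrm{id}\otimes\omega)\Delta a$. By (1), the action on $\mathcal O_{q,\lambda}$ is unitarily a multiple of $V_\lambda$. For bounded $\omega$,
$$\|\omega\triangleright a\|\le\|\omega\|\|a\|,\qquad\|\omega|_{V_\lambda}\|\le\|\omega\|.$$

Weights of elements of $\mathcal O_q$ refer to the action $\triangleright$. The projection $1_\mu$ onto weight $\mu$ is a functional of norm one, given by integration over $T$.

For a state $\psi$, put $\psi\star a=(\psi\otimes\mathrm{id})\Delta a$. This map is unital and completely positive, preserves $h$, and commutes with $\triangleright$.

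For a set $\Sigma$ of simple roots, let $U_q(\mathfrak l)$ be generated by the Cartan part and the $E_i,F_i$ with $\alpha_i\in\Sigma$. Its invariants in $\mathcal O_q$ form the coordinate algebra of a *quantum flag manifold*. We write $\mathcal B_q$ for this algebra or for $\mathcal O_q$ itself, and $B_q$ for its closure.

**Continuity in $q$.** Each $V_\lambda$ can be realised on a fixed weight-graded Hilbert space so that $E_i,F_i$ are continuous in $q\in(0,1]$. A *section* is a family $a_q\in\mathcal O_{q,\mathcal F}$, with $\mathcal F$ fixed, that has continuous coefficients. Sections form a \*-algebra and make $(A_q)$ a continuous field [NT2, §1].

By Blanchard's theorem [Bl], a separable unital continuous field of nuclear C\*-algebras over a compact metrisable space embeds unitally in the trivial field whose fibre is the Cuntz algebra $\mathfrak C$ on two generators. So there are unital embeddings
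$$\Psi_q:A_q\to\mathfrak C\qquad(q\in J)$$
such that $q\mapsto\Psi_q(a_q)$ is norm continuous for every section.

We repeatedly use an elementary fact. The joint kernel of continuous families of linear maps on a finite-dimensional space varies continuously if its dimension is constant. This applies to spaces of $U_q(\mathfrak l)$-invariants, whose dimensions are determined by characters.

**The $R$-matrix.** For $q<1$ we have
$$\mathcal R=\Pi\Big(1+\sum_i(q_i-q_i^{-1})F_i\otimes E_i+\cdots\Big).$$
Here $\Pi$ acts by $q^{(\mu,\nu)}$ on a tensor product of vectors of weights $\mu,\nu$, and the omitted terms have higher degree in the $F_i$ and $E_i$. Both $\mathcal R$ and $\mathcal R_{21}^{-1}$ intertwine $\Delta$ with $\Delta^{\mathrm{op}}$. The product formula for $\mathcal R$ shows that, on each $V_\lambda\otimes V_\nu$,
$$\frac{\mathcal R-\mathcal R_{21}^{-1}}{q-q^{-1}}\longrightarrow\sum_aX_a\otimes X_a\qquad(q\to1), \tag{2}$$
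where $(X_a)$ is an orthonormal basis of $\sqrt{-1}\operatorname{Lie}(G)$.

## 3. A parametrix, uniform in $q$

### 3.1 Rank one

The algebra $\mathcal O(SU_q(2))$ has generators $\alpha,\gamma$ of weight one, with $\gamma$ normal and
$$\alpha\gamma=q\gamma\alpha,\quad\alpha\gamma^*=q\gamma^*\alpha,\quad\alpha^*\alpha+\gamma^*\gamma=1=\alpha\alpha^*+q^2\gamma^*\gamma.$$
The operator $E$ kills $\alpha$ and $\gamma$, while $E\triangleright\alpha^*=q^{1/2}\gamma$ and $E\triangleright\gamma^*=-q^{-1/2}\alpha$. Also $h(z\alpha)=q^2h(\alpha z)$, and $\gamma$ lies in the centraliser of $h$.

Put $t_m=\sum_{j=0}^mq^{2j}$. From (1) and the relations,
$$\|\alpha^{*m}\|_2^2=\frac1{t_m},\qquad \|\alpha^{*m}\gamma^*\|_2^2=q^{-2m}\|\gamma\alpha^{*m}\|_2^2=\frac1{t_mt_{m+1}}. \tag{3}$$

The functionals in the next lemma are variants of the Berezin states of [AKK, KK].

**Lemma 1.** *Let $q\in(0,1]$, $n\in\mathbb Z$ and $m\ge\max(2|n|,1)$. Put*
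$$\phi_m(x)=t_{m+n}\,h(\alpha^mx\alpha^{*(m+n)}).$$
*Then $\|\phi_m\|\le2$. There is a functional $\omega_m$ with $\|\omega_m\|\le33m^{-1/2}$ such that*
$$\varepsilon(x)-\phi_m(x)=\omega_m(E\triangleright x)$$
*for every $x\in\mathcal O(SU_q(2))$ of weight $n$.*

*Proof.* Put $p=m+n$. Since $t_j$ increases and $t_j/(j+1)$ does not, $1/2\le t_p/t_m\le2$. By (3), $\|\phi_m\|\le(t_p/t_m)^{1/2}\le2$.

We first check that $\phi_m(x)\to\varepsilon(x)$ for $x$ of weight $n$. The bound $q^{2j}/t_j\le1/(j+1)$ gives $t_p/t_m\to1$. This settles the case where $x$ is a power of $\alpha$ or $\alpha^*$. For a monomial $x$ ending in $\gamma$ or $\gamma^*$, (3) gives $|\phi_m(x)|\le2q^pt_{p+1}^{-1/2}\to0$. These two kinds of monomials span the weight space.

Let $y=\alpha^{*(p+1)}\gamma^*$. The twisted Leibniz rule gives $E\triangleright\alpha^{*(p+1)}=q^{1/2-p}t_p\alpha^{*p}\gamma$, and hence
$$E\triangleright y=q^{1/2-p}\big(t_p\alpha^{*p}-q^{-2}t_{p+1}\alpha^{*(p+1)}\alpha\big).$$
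By invariance of $h$,
$$0=h(E\triangleright(\alpha^mxy))=q^mh(\alpha^m(E\triangleright x)y)+q^ph(\alpha^mx(E\triangleright y)).$$
Using $h(z\alpha)=q^2h(\alpha z)$, this becomes
$$\phi_{m+1}(x)-\phi_m(x)=q^{m-1/2}h(\alpha^m(E\triangleright x)y).$$

By (3), the right side is a functional of $E\triangleright x$ of norm at most
$$q^{m-1/2}(t_mt_{p+1}t_{p+2})^{-1/2}\le2q^{m-1/2}t_m^{-3/2}.$$
With $k=\lfloor m/3\rfloor$, the arithmetic–geometric mean inequality gives $t_m\ge t_k\ge(k+1)q^k\ge(m/3)q^{m/3}$. So the norm is at most $11m^{-3/2}$. Summing from $m$ to infinity proves the lemma. ∎

By invariance of $h$ under both circle actions, $\phi_m$ acts diagonally in the weight basis of each simple module. The same is true of the functionals $h(\,\cdot\,(\gamma^*\gamma)^k)$.

### 3.2 The Haar state along a reduced word

Fix a reduced word $s_{i_1}\cdots s_{i_N}$ for the longest element of the Weyl group. Let $\mathrm{res}_k:A_q\to C(SU_{q_{i_k}}(2))$ be restriction to the corresponding simple root subgroup. Define the \*-homomorphism
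$$\Theta(a)=\mathrm{res}_1(a_{(1)})\otimes\cdots\otimes\mathrm{res}_N(a_{(N)}).$$
Let $\tilde h$ be the product Haar state on its target. Put
$$m_k=\langle s_{i_{k+1}}\cdots s_{i_N}\rho,\alpha_{i_k}^\vee\rangle-1\ge0,\qquad\Gamma=\bigotimes_k(\gamma^*\gamma)^{m_k}.$$

**Lemma 2.** *If $a\in\mathcal O_q$ has weight zero, then $\tilde h(\Theta(a)\Gamma)=\tilde h(\Gamma)h(a)$.*

*Proof.* Let $q<1$, and let $\pi$ be the standard representation of quantum $SU(2)$ on $\ell^2(\mathbb N_0)$. The theorem of Reshetikhin and Yakimov [RY, Theorem 5.2 and Proposition 4.3], whose parameter is our $q^{-1}$, states that
$$h=(\tau_1\circ\mathrm{res}_1)\cdots(\tau_N\circ\mathrm{res}_N)\,1_0.$$
Here $\tau_k$ is the state proportional to $\operatorname{Tr}\pi(\,\cdot\,(\gamma^*\gamma)^{m_k+1})$.

By the rank one case of this formula, $\tau_k$ agrees on weight zero with the state $\tau_k'$ proportional to $h(\,\cdot\,(\gamma^*\gamma)^{m_k})$. Each $\tau'_k\circ\mathrm{res}_k$ preserves weights, so it commutes with $1_0$. Working from right to left, we may therefore replace every $\tau_k$ by $\tau_k'$. This is the assertion. The case $q=1$ follows by continuity. ∎

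### 3.3 The parametrix

**Proposition 3.** *Given $J$, $\mu\in P$ and $\eta>0$, there is a finite set $\mathcal F\subset P_+$ such that for every $q\in J$ we can write*
$$1_\mu=\psi+\omega_0+\sum_i\omega_iE_i1_\mu, \tag{4}$$
*where $\psi$ vanishes on $V_\lambda$ for $\lambda\notin\mathcal F$, and $\omega_0$ and all $\omega_i$ are functionals on $A_q$ of norm at most $\eta$.*

*Proof.* All constants below are independent of $q\in J$.

*Step 1.* Let $\varphi_k=\phi_m\circ\mathrm{res}_k$, where $\phi_m$ is taken from Lemma 1 with $n=\mu_{i_k}$. These functionals preserve weights. Moreover $(1-\varphi_k)1_\mu=\omega^{(k)}E_{i_k}1_\mu$ with $\|\omega^{(k)}\|\le33m^{-1/2}$.

Put $\varphi=\varphi_1\cdots\varphi_N1_\mu$. Telescoping gives
$$1_\mu-\varphi^2=(1+\varphi)(1_\mu-\varphi)=\sum_k(1+\varphi)\varphi_1\cdots\varphi_{k-1}\,\omega^{(k)}E_{i_k}1_\mu.$$
Since $\|\varphi_k\|\le2$, we can fix $m$ so large that the right side has the form $\sum_i\omega_iE_i1_\mu$ with $\|\omega_i\|\le\eta$. It remains to approximate $\varphi^2=\varphi1_\mu\varphi$ within $\eta$ by a functional supported on a fixed finite set.

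*Step 2.* By the modular property of $h$,
$$\varphi(a)=\tilde h\big(g^*\Theta(1_\mu\triangleright a)\big)$$
for a polynomial $g$ whose norm is bounded on $J$. For $\delta>0$ put
$$\chi=\bigotimes_k\min(1,\gamma^*\gamma/\delta)^{m_k},\qquad\varphi'(a)=\tilde h\big(g^*\Theta(1_\mu\triangleright a)\chi\big).$$

The Haar distribution of $\gamma^*\gamma$ in $SU_q(2)$ has mass $(1-q^2)q^{2j}$ at $q^{2j}$ if $q<1$, and is uniform on $[0,1]$ if $q=1$. In both cases $[0,\delta)$ has mass at most $\delta$. Thus
$$\|\varphi-\varphi'\|\le\|g\|_2\|1-\chi\|_2\le\|g\|_2\sqrt{N\delta}.$$
Fix $\delta$ so that $\zeta=\varphi'1_\mu\varphi'$ satisfies $\|\varphi^2-\zeta\|\le\eta/2$.

We have $\chi^2\le\delta^{-\sum m_k}\Gamma$, and both sides lie in the centraliser of $\tilde h$. For $b=1_\mu\triangleright a$, the element $b^*b$ has weight zero. So Lemma 2 gives
$$\|\Theta(b)\chi\|_2^2\le C\,\tilde h(\Theta(b^*b)\Gamma)\le C\|b\|_2^2\le C\|a\|_2^2.$$
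Consequently, with a new constant,
$$|\varphi'(a)|\le C\|a\|_2. \tag{5}$$

*Step 3.* We use the large dimension of the representations, in the spirit of [SX]. Apply (5) and (1) to $c_{\xi,v}$ with $\xi$ of weight $\mu$. This gives
$$\|1_\mu\varphi'|_{V_\lambda}\|\le C(\dim V_\lambda)^{-1/2}.$$
Let $\mathcal F=\{\lambda:\dim V_\lambda\le M\}$, a finite set. Let $a'$ be the component of $a$ orthogonal to $\mathcal O_{q,\mathcal F}$. Applying (5) again,
$$|\zeta(a')|\le C\|1_\mu\varphi'\triangleright a'\|_2\le C'M^{-1/2}\|a'\|_2\le C'M^{-1/2}\|a\|.$$
Take $M$ so large that $C'M^{-1/2}\le\eta/2$. Set $\psi(a)=\zeta(a-a')$ and $\omega_0=\varphi^2-\psi$. ∎

## 4. Quantum metrics

### 4.1 A general theorem

Call a family of seminorms $L_q$ on $\mathcal B_q$, $q\in(0,1]$, *admissible* if it has the following properties.

* **(L1)** $L_q(1)=0$, $L_q(a^*)=L_q(a)$, and $L_q(\psi\star a)\le L_q(a)$ for all states $\psi$.
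* **(L2)** $q\mapsto L_q(a_q)$ is continuous for every section with values in $\mathcal B_q$.
* **(L3)** For each $J$ there are constants such that, for $q\in J$ and $\mu\in P$,
$$\|H_i\triangleright a\|\le CL_q(a),\qquad\|E_i1_\mu\triangleright a\|\le C_\mu L_q(a).$$

By (L3), an element of $\ker L_q$ has weight zero and is killed by all $E_i$. So it is a scalar. Put
$$\mathcal K_q=\{a=a^*\in\mathcal B_q: h(a)=0,\ L_q(a)\le1\}.$$

**Theorem 4.** *Let $(L_q)$ be admissible.*

1. *For $q_0\in(0,1]$ and $\eta>0$ there are finitely many sections $b^j$ such that, for all $q$ near $q_0$, the elements $b^j_q$ lie in $\mathcal K_q$ and form an $\eta$-net in it.*
2. *Each $(B_q,L_q)$ is a compact quantum metric space, and the family is continuous in the quantum Gromov–Hausdorff distance.*

*Proof.* (1) Take $J$ containing a neighbourhood of $q_0$ in $(0,1]$. By (L3), $\|a-t\triangleright a\|\le C\operatorname{dist}(t,1)L_q(a)$ for $t\in T$. So a suitable Fejér kernel on $T$ gives a finite sum $\sum c_\mu1_\mu$ with
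$$\Big\|a-\sum c_\mu1_\mu\triangleright a\Big\|\le\tfrac\eta2L_q(a).$$
Apply Proposition 3, with a sufficiently small tolerance, to each of these weights. By (L3), we obtain a finite set $\mathcal F$ such that
$$\operatorname{dist}(a,\mathcal O_{q,\mathcal F})\le\eta(\|a\|+L_q(a))\qquad(a\in\mathcal B_q,\ q\in J). \tag{6}$$

As in [AKK, KK], we now smooth by a state close to the counit. Since $h$ is faithful, convex combinations of states $h(x^*\cdot x)/h(x^*x)$ with $x\in\mathcal O_{q_0}$ are weak\* dense in the state space. Choose such a combination close to $\varepsilon$, and extend the elements $x$ to sections. For $q$ near $q_0$ this gives states $\psi_q$ with two properties:

* they vanish on $\mathcal O_{q,\lambda}$ for $\lambda$ outside a fixed finite set $\mathcal F'$;
* $\|\psi_q\star b-b\|\le\eta\|b\|$ for $b\in\mathcal O_{q,\mathcal F}$.

Thus $\psi_q\star a\in\mathcal B_q\cap\mathcal O_{q,\mathcal F'}$. A nearest point $b$ in (6) has $\|b\|\le2\|a\|$, so
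$$\|a-\psi_q\star a\|\le4\eta(\|a\|+L_q(a)). \tag{7}$$

The self-adjoint elements of $\mathcal B_q\cap\mathcal O_{q,\mathcal F'}\cap\ker h$ form a real vector bundle of finite rank, on which $L_q$ is a continuous family of norms. Its unit balls $\mathcal K_q\cap\mathcal O_{q,\mathcal F'}$ are therefore uniformly bounded near $q_0$. By (L1) they contain $\psi_q\star\mathcal K_q$.

Taking $\eta=1/8$ in (7) shows that the sets $\mathcal K_q$ are bounded by a single constant $C_0$ near $q_0$. For arbitrary $\eta$, (7) then shows that $\mathcal K_q\cap\mathcal O_{q,\mathcal F'}$ is $4\eta(C_0+1)$-dense in $\mathcal K_q$ for $q$ near $q_0$. Take a fine finite net in the open unit ball at $q_0$ and extend it by a trivialisation of the bundle. Since $\eta$ was arbitrary, this proves (1).

(2) By (1), $\mathcal K_q$ is totally bounded. This is Rieffel's criterion for a compact quantum metric space [Ri1, Theorem 1.8].

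We use the embeddings $\Psi_q$ as in [Li]. By (1), $\Psi_q(\mathcal K_q)\to\Psi_{q_0}(\mathcal K_{q_0})$ in Hausdorff distance. When this distance is less than $\delta$, the seminorm
$$\mathsf T(a,b)=\max\{L_q(a),\,L_{q_0}(b),\,\delta^{-1}\|\Psi_q(a)-\Psi_{q_0}(b)\|\} \tag{8}$$
has quotients $L_q$ and $L_{q_0}$ on self-adjoint elements. It is a Lip-norm by the same criterion.

A state on either summand extends to $\mathfrak C$. Restricting the extension to the other summand gives a state at $\mathsf T$-distance at most $\delta$. So the quantum Gromov–Hausdorff distance [Ri2] is at most $\delta$. ∎

### 4.2 Proof of Theorem A

Fix a nontrivial simple module $V$, with an orthonormal basis of vectors $v_j$ of weights $\nu_j$. Define
$$\nabla_{jk}=(\mathrm{id}\otimes\langle v_j,\cdot\,v_k\rangle)\Big(\frac{\mathcal R-\mathcal R_{21}^{-1}}{q-q^{-1}}\Big)\in U_q,$$
using (2) at $q=1$. For $a\in\mathcal B_q$ put
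$$L_q^\nabla(a)=\max_{b\in\{a,a^*\}}\Big\|\sum_{j,k}(\nabla_{jk}\triangleright b)^*(\nabla_{jk}\triangleright b)\Big\|^{1/2}.$$
For $SU(2)$ and $\dim V=2$, the $\nabla_{jk}$ are twisted derivations of the kind used in [KK].

Property (L1) holds because $\psi\star$ is completely contractive and commutes with $\triangleright$. Property (L2) follows from (2) and continuity of the field.

For (L3), choose $j,k$ with $\langle v_j,F_iv_k\rangle\ne0$; this can be done locally uniformly in $q$. Then
$$\nabla_{jk}=\frac{q_i-q_i^{-1}}{q-q^{-1}}\langle v_j,F_iv_k\rangle E_iK_{\nu_k}^{-1}.$$
Multiplying on the left by $1_{\mu+\alpha_i}$ gives the bound for $E_i1_\mu$.

Next, $\nabla_{jj}$ acts on weight $\mu$ by $[(\nu_j,\mu)]_q$. Write $q=e^{-u}$. The function $x/[x]_q=x\sinh u/\sinh(ux)$ is the Fourier transform of a positive measure of mass $\sinh u/u$. Averaging torus translations against this measure shows that the operator acting on weight $\mu$ by $(\nu_j,\mu)$ is bounded by $CL_q^\nabla$. The $\nu_j$ span $P\otimes\mathbb R$, so the same holds for each $H_i$.

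Theorem 4 now applies. At $q=1$, (2) gives
$$\sum_{j,k}|\nabla_{jk}f|^2=c_V\sum_a|X_af|^2$$
with $c_V>0$. So on real functions $L_1^\nabla$ is the Riemannian Lipschitz constant. By left convolution, every Lipschitz function is a uniform limit of elements of $\mathcal B_1$ with no larger Lipschitz constant. Hence $L_1^\nabla$ gives the Riemannian distance. ∎

## 5. The Dolbeault–Dirac operator

### 5.1 Definition

From now on, $\Sigma$ omits exactly one simple root $\alpha_s$, which has coefficient one in $\theta$. This is the irreducible case. Let $U_q(\mathfrak p)$ be generated by $U_q(\mathfrak l)$ and $E_s$. Put
$$\mathfrak u=\operatorname{ad}(U_q(\mathfrak l))E_s,\qquad\operatorname{ad}(y)x=y_{(1)}xS(y_{(2)}).$$
Let $\mathbb S=\bigoplus_j\mathbb S_j$ be the graded algebra generated by $\mathbb S_1=\mathfrak u$.

We use the following results of Zwicknagl [Zw]; see [KTS, §3]. They are stated there for $q>1$, and are transferred by the standard isomorphism $U_q\cong U_{1/q}$ and the involution.

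* $\mathfrak u$ is the simple $U_q(\mathfrak l)$-module of lowest weight $\alpha_s$. Its dimension $n$ is the complex dimension of the flag manifold.
* $\mathbb S$ is a quadratic Koszul algebra with Hilbert series $(1-z)^{-n}$.
* $\mathbb S$ is spanned by the PBW monomials in the root vectors of the nilradical. Hence multiplication $\mathbb S\otimes U_q(\mathfrak l)\to U_q(\mathfrak p)$ is bijective.

Fix an integer multiple $\varpi$ of the $s$-th fundamental weight; it labels the line bundle. Let $\Lambda^k\subset\mathfrak u^{\otimes k}$ consist of the tensors killed by multiplication of any two adjacent factors. Put
$$Y^k=\Lambda^k\otimes\mathbb C_\varpi,\qquad Z_k=U_q(\mathfrak p)\otimes_{U_q(\mathfrak l)}Y^k=\mathbb S\otimes Y^k.$$
The Koszul differential $d:Z_{k+1}\to Z_k$ multiplies the first tensor factor of $Y^{k+1}$ into $\mathbb S$. It is $U_q(\mathfrak p)$-linear. Koszulity says that the complex is exact at $\mathbb S_j\otimes Y^k$ whenever $j+k>0$. It also gives $\dim\Lambda^k=\binom nk$.

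These objects are continuous in $q\in(0,1]$. Indeed, a continuous model of the simple module $\mathfrak u$ gives an orthonormal weight basis $x_1=E_s,x_2,\dots,x_n$. Each $x_j$ is a combination, with continuous coefficients, of finitely many words $yE_sy'$, where $y,y'$ are words in the $E_i$ with $i\ne s$. The spaces $\Lambda^k$ and $\ker(\mathfrak u^{\otimes j}\to\mathbb S_j)$ have constant dimension. Since the $V_\lambda$ separate the points of $U_q$, they are joint kernels of continuous families of maps, and so vary continuously.

Let $Y=\bigoplus Y^k$, and let $W=\bigoplus W^k$ be its dual, with the action defined through $S^{-1}$. For a $U_q$-module $M$ we then have $(W\otimes M)^{\mathfrak l}=\operatorname{Hom}_{\mathfrak l}(Y,M)$. The formula $(\eth f)(x\otimes w)=xf(w)$, restricted to $Y^{k+1}\subset\mathfrak u\otimes Y^k$, defines an operator
$$\eth=\sum_je_j\otimes x_j\quad\text{on }W\otimes M,\qquad e_j:W^k\to W^{k+1}.$$
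It has square zero. It commutes with $U_q(\mathfrak l)$ because the action map $\mathfrak u\otimes M\to M$ does. Let $\bar\partial$ be its restriction to the invariants. Under the identification $\operatorname{Hom}_{\mathfrak l}(Y^k,M)=\operatorname{Hom}_{\mathfrak p}(Z_k,M)$ we have $\bar\partial f=f\circ d$.

Fix **any** continuous family of inner products making the $W^k$ mutually orthogonal unitary $U_q(\mathfrak l)$-modules. Then $\eth^*$ also commutes with $U_q(\mathfrak l)$. Put
$$\Omega_{q,\lambda}=(W\otimes\mathcal O_{q,\lambda})^{\mathfrak l},\qquad\Omega_q=\bigoplus_\lambda\Omega_{q,\lambda}.$$
Let $\mathcal H_q$ be the closure of $\Omega_q$ in $W\otimes L^2(G_q)$. The algebra $B_q$ acts on it by left multiplication. The *Dolbeault–Dirac operator* $D_q$ is the self-adjoint direct sum of the operators $\bar\partial+\bar\partial^*$ on the finite-dimensional spaces $\Omega_{q,\lambda}$.

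This is the Koszul description [KTS] of the Heckenberger–Kolb Dolbeault complex [HK]. Up to conventions and the normalisation of inner products, it includes the operators of [DS] and [DD].

One choice of inner products, which we call *standard*, views $W^k$ as a quotient of the $k$-th tensor power of the dual of $\mathfrak u$ and multiplies the quotient inner product by $k!$. At $q=1$ it satisfies $e_ie_j^*+e_j^*e_i=\delta_{ij}$. Then $D_1$ is the classical Dolbeault–Dirac operator, and its Connes distance is the geodesic distance of a symmetric Kähler metric.

### 5.2 The metric

For $b\in B_q$ put
$$L_q(b)=\sup_{t\ne0}\|[e^{itD_q},b]\|/|t|.$$
As is standard, $L_q(b)$ is finite exactly when $b$ preserves $\operatorname{dom}D_q$ and $[D_q,b]$ is bounded. In that case it equals $\|[D_q,b]\|$.

**Proposition 5.** *The representation of $B_q$ is faithful. The restrictions of $L_q$ to $\mathcal B_q$ are finite and form an admissible family. The closure of $\mathcal K_q$ is $\{b=b^*\in B_q:h(b)=0,\ L_q(b)\le1\}$.*

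*Proof.* Applying $\operatorname{ad}(U_q(\mathfrak l))$ to $E_s$ shows that $\Delta x\in x\otimes1+U_q(\mathfrak l)\otimes\mathfrak u$ for $x\in\mathfrak u$. Thus $x\triangleright(ba)=(x\triangleright b)a+b(x\triangleright a)$ for $b\in\mathcal B_q$ and $a\in\mathcal O_q$. Hence $[D_q,b]$ is the restriction to $\mathcal H_q$ of
$$\partial(b)=\sum_j\big(e_j\otimes(x_j\triangleright b)-e_j^*\otimes(x_j\triangleright b^*)^*\big)\in\operatorname{End}W\otimes A_q.$$
Both $1\otimes b$ and $\partial(b)$ belong to the C\*-algebra of elements of $\operatorname{End}W\otimes A_q$ that commute with the projection onto $\mathcal H_q$. We claim that this algebra acts faithfully on $\mathcal H_q$.

Every finite-dimensional simple $U_q(\mathfrak l)$-module with weights in $P$ is generated by an extremal vector of some $V_\lambda$. So there is a $U_q(\mathfrak l)$-linear surjection $p:M\to W$ from a finite-dimensional $U_q$-module. Let $u\in\operatorname{End}M\otimes\mathcal O_q$ be its corepresentation matrix. By the antipode identity, the columns of $(p\otimes1)u^{-1}$ lie in $\Omega_q$. Multiplying on the right by $u$ shows that $\Omega_q\mathcal O_q=W\otimes\mathcal O_q$. Since $h$ is faithful, an element vanishing on $\mathcal H_q$ annihilates $\Omega_q\mathcal O_q$, and so is zero. This proves the claim.

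Therefore $L_q(b)=\|\partial(b)\|$, which gives (L2). The block of $\partial(b)$ from $W^0$ to $W^1$ controls $E_s\triangleright b$. The other $E_i$ and all $H_i$ kill $b$. This gives (L3).

The formula $x\otimes w\otimes a\mapsto a_{(1)}x\otimes w\otimes a_{(2)}$ defines a unitary on $L^2(G_q)\otimes\mathcal H_q$; its inverse uses $S^{-1}(a_{(1)})$ in place of $a_{(1)}$. It commutes with $1\otimes e^{itD_q}$ and conjugates $1\otimes b$ to $\Delta b$. Slicing by a state gives $L_q(\psi\star b)\le L_q(b)$ for all $b\in B_q$. This proves (L1).

Finally, choose finitely supported states $\psi\to\varepsilon$, as in the proof of Theorem 4. Then $\psi\star b\in\mathcal B_q$ and $\psi\star b\to b$. Together with lower semicontinuity of $L_q$, this proves the last assertion. ∎

Theorem 4 now gives part (2) of Theorem B and the Gromov–Hausdorff statement in part (3).

## 6. Compact resolvent

On $\Omega_{q,\lambda}$, the operator $D_q$ is unitarily a direct sum of copies of $D=\bar\partial+\bar\partial^*$ on $\operatorname{Hom}_{\mathfrak l}(Y,V_\lambda)$. We work on the latter space. Its Hilbert norm is equivalent to the operator norm, uniformly in $\lambda$ and in $q\in J$.

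### 6.1 Away from $q=1$

**Proposition 6.** *Put $R=q^{-(\lambda,\theta)/2}$. Uniformly in $\lambda$, and in $q$ in a compact subset of $(0,1)$,*
$$C^{-1}R\|f\|\le\|f\|+\|Df\|\le CR\|f\|\qquad(f\in\operatorname{Hom}_{\mathfrak l}(Y,V_\lambda)).$$

The proof is a quantitative relative of the Casselman–Osborne argument on the action of the centre on Lie algebra cohomology [CO]. We construct a chain map of size $R^2$, and show that it is homotopic to a map of size $R$ through a homotopy of size $R$.

*Proof. Step 1: first-order operators have size $R$.* In the simple $U_q(\mathfrak{sl}_2)$-module of highest weight $l$, a unit vector $v$ of weight $k$ satisfies
$$\|Ev\|^2=q^{k+2}\Big[\frac{l-k}2\Big]_q\Big[\frac{l+k}2+1\Big]_q\le C_kq^{-l}.$$
Every weight $\nu$ of $V_\lambda$ satisfies $(\nu,\alpha_s)\le(\lambda,\theta)$. So $E_s$ has norm at most $CR$ on any fixed weight space of $V_\lambda$.

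The spaces $f(Y)$ and $\mathfrak uf(Y)$ are $U_q(\mathfrak l)$-submodules whose weights lie in a fixed finite set. Hence the $E_i$ with $i\ne s$ are uniformly bounded on them. Writing $x_j$ in terms of the words $yE_sy'$ gives $\|(1\otimes x_j)f\|\le CR\|f\|$. This proves the upper bound. It also shows that the $U_q(\mathfrak p)$-linear extension of $f$ satisfies
$$\|f|_{(\mathbb S_0\oplus\mathbb S_1)\otimes Y}\|\le CR\|f\|. \tag{9}$$

*Step 2: a natural map of size $R^2$.* Take $V=V_\theta$, with an orthonormal basis $v_j$ of weights $\nu_j$ and dual basis $v^j$. Give the dual module $V^*$ a continuous family of invariant inner products. Put
$$\ell_{jk}=(\mathrm{id}\otimes\langle v_j,\cdot\,v_k\rangle)(\mathcal R_{21}^{-1}).$$
These are polynomials in the $E_i$ and $K_\nu$, with coefficients continuous on $(0,1)$. In particular they lie in $U_q(\mathfrak p)$. Also $\ell_{jj}=K_{\nu_j}^{-1}$.

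For any $U_q(\mathfrak p)$-module $M$, define $\Phi(M)=V\otimes M\otimes V^*$ and
$$\iota_M:M\to\Phi(M),\qquad w\mapsto\sum_{j,k}v_j\otimes\ell_{jk}w\otimes v^k.$$
This is coevaluation followed by a braiding. The intertwining relation for $\mathcal R_{21}^{-1}$, applied to an element of $U_q(\mathfrak p)$, is an identity in $U_q(\mathfrak p)\otimes\operatorname{End}V$. So $\iota_M$ is $U_q(\mathfrak p)$-linear. It is natural in $M$.

For $M=V_\lambda$, the map $\iota_\lambda=\iota_{V_\lambda}$ and its adjoint are $U_q$-linear. By Schur's lemma, $\iota_\lambda^*\iota_\lambda=c_\lambda^2$, where $c_\lambda=\|\iota_\lambda\|$. Evaluating the component $j=k$ with $\nu_j=\theta$ on a highest weight vector gives
$$c_\lambda\ge C^{-1}q^{-(\lambda,\theta)}=C^{-1}R^2. \tag{10}$$

*Step 3: removing the second-order part.* Grade weights by their coefficient of $\alpha_s$. Both $V$ and $V^*$ have degrees $-1,0,1$. Let $\mathrm{pr}$ be the $U_q(\mathfrak l)$-linear projection of $\Phi(M)$ onto $V_{(-1)}\otimes M\otimes V^*_{(-1)}$. Its kernel is a $U_q(\mathfrak p)$-submodule, because $U_q(\mathfrak p)$ does not lower degrees.

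Any $U_q(\mathfrak l)$-linear map $Y^k\to\Phi(Z_k)$ preserves weights. It therefore takes values in
$$\bigoplus_{a+b+j=0}V_{(a)}\otimes(\mathbb S_j\otimes Y^k)\otimes V^*_{(b)}.$$
Here $j\le2$, and $\mathrm{pr}$ selects exactly the summand with $j=2$.

Write $d$ also for $\Phi(d)$, and $\iota$ for the chain map $(\iota_{Z_k})$. We construct $U_q(\mathfrak p)$-linear maps $\kappa_k:Z_k\to\Phi(Z_{k+1})$, with $\kappa_k=0$ for $k<0$, such that
$$r_k:=\iota-d\kappa_k-\kappa_{k-1}d\quad\text{satisfies}\quad\mathrm{pr}\circ r_k=0. \tag{11}$$

Suppose this has been done in degrees below $k$, and put $g=\iota-\kappa_{k-1}d$ on $Z_k$. For $k>0$ we have $dg=r_{k-1}d$, so $d\circ\mathrm{pr}\circ g=0$. For $k=0$ this is automatic. Thus, for $w\in Y^k$, the element $\mathrm{pr}(gw)$ is a cycle in $V_{(-1)}\otimes(\mathbb S_2\otimes Y^k)\otimes V^*_{(-1)}$. By Koszul exactness it is a boundary.

Let $\sigma$ be the Moore–Penrose inverse of $d:\mathbb S_1\otimes Y^{k+1}\to\mathbb S_2\otimes Y^k$, taken for the inner products induced from tensor powers of $\mathfrak u$. It is $U_q(\mathfrak l)$-linear. Set
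$$\kappa_kw=(1\otimes\sigma\otimes1)\,\mathrm{pr}(gw)\qquad(w\in Y^k),$$
and extend $U_q(\mathfrak p)$-linearly. Then $r_k$ maps the generating space $Y^k$ into the submodule $\ker\mathrm{pr}$. This proves (11).

By construction,
$$\kappa(Y)\ \text{and}\ r(Y)\ \text{lie in}\ V\otimes\big((\mathbb S_0\oplus\mathbb S_1)\otimes Y\big)\otimes V^*. \tag{12}$$
The maps $\kappa|_Y$ and $r|_Y$ do not involve $\lambda$. They are also continuous in $q$. Indeed, exactness makes the rank of $d$ constant, so $\sigma$ is continuous, and the recursion has finitely many steps. Their norms are therefore uniformly bounded.

*Step 4: the estimate.* For a $U_q(\mathfrak p)$-linear map $f:\bigoplus_kZ_k\to V_\lambda$, define two maps of the same kind:
$$Qf=c_\lambda^{-2}\iota_\lambda^*\Phi(f)r,\qquad\mathsf Hf=c_\lambda^{-2}\iota_\lambda^*\Phi(f)\kappa.$$
By (9), (10) and (12), both $\|Q\|$ and $\|\mathsf H\|$ are at most $CR/c_\lambda\le C'/R$.

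Naturality gives $\iota_\lambda f=\Phi(f)\iota$. Substitute (11) and apply $c_\lambda^{-2}\iota_\lambda^*$ to get
$$f=Qf+\mathsf H\bar\partial f+\bar\partial\mathsf Hf.$$
Taking the inner product with $f$ yields
$$\|f\|^2\le C'R^{-1}\|f\|\big(\|f\|+\|\bar\partial f\|+\|\bar\partial^*f\|\big).$$
Since $\|Df\|^2=\|\bar\partial f\|^2+\|\bar\partial^*f\|^2$, the lower bound follows. ∎

The dimension of $\Omega_{q,\lambda}$ grows at most polynomially in $\lambda$, and $(\lambda,\theta)\ge c|\lambda|$ on $P_+$ for some $c>0$. So Propositions 5 and 6 prove part (1) of Theorem B for $q<1$. The case $q=1$ is classical.

### 6.2 Uniformity up to $q=1$

**Proposition 7.** *Given $J$ and $\eta>0$, there is a finite set $\mathcal F$ such that $\|f\|\le\eta\|Df\|$ for all $q\in J$, $\lambda\notin\mathcal F$ and $f\in\operatorname{Hom}_{\mathfrak l}(Y,V_\lambda)$.*

*Proof.* By Proposition 6, it suffices to treat one interval $[q_1,1]$, with $q_1<1$ independent of $\eta$.

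The assertion does not depend on the inner products on $W$. If it holds, then $\bar\partial^*D^{-2}$ is a contracting homotopy for $\bar\partial$ of norm at most $\eta$. Conversely, a contracting homotopy $\mathsf H$ gives $\|f\|\le2\|\mathsf H\|\|Df\|$. Changing the inner products changes $\|\mathsf H\|$ by a bounded factor. So we may use the standard ones.

The span $\bar{\mathfrak u}$ of the $x_j^*$ is a continuous family of $U_q(\mathfrak l)$-modules, since $\operatorname{ad}(y)(x^*)=(\operatorname{ad}(S(y)^*)x)^*$. At $q=1$ the vector $E_s\otimes E_s^*$ generates $\mathfrak u\otimes\bar{\mathfrak u}$, being a lowest weight vector tensored with a highest weight vector. Choose words in the generators of $U_q(\mathfrak l)$ that carry it to a basis at $q=1$. They also do so for $q$ near $1$.

Apply these words, by the adjoint action, to the relation
$$E_sE_s^*=q_s^{-2}E_s^*E_s+[H_s]_{q_s}K_s.$$
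Taking linear combinations, we obtain for $q$ near $1$
$$x_ix_j^*=\sum_{k,l}c_{ij}^{kl}(q)\,x_k^*x_l+y_{ij}(q).$$
The coefficients are continuous, and cocommutativity at $q=1$ gives $c_{ij}^{kl}(1)=\delta_{jk}\delta_{il}$. The elements $y_{ij}(q)\in U_q(\mathfrak l)$ act on $Y$ by operators continuous in $q$. Since $(1\otimes y)f=f\circ y$ for $y\in U_q(\mathfrak l)$, we get $\|(1\otimes y_{ij})f\|\le C\|f\|$.

Now
$$\eth^*\eth+\eth\eth^*=\sum_{k,l}T_{kl}\otimes x_k^*x_l+\sum_{i,j}e_ie_j^*\otimes y_{ij},\qquad T_{kl}=e_k^*e_l+\sum_{i,j}c_{ij}^{kl}e_ie_j^*.$$
The block matrix $(T_{kl})$ is the identity at $q=1$. So its real part is at least $1/2$ on some interval $[q_1,1]$. On that interval,
$$\|Df\|^2\ge\tfrac12\sum_j\|(1\otimes x_j)f\|^2-C\|f\|^2.$$
Since $x_1=E_s$ and the other $E_i$ lie in $U_q(\mathfrak l)$, it follows that $\|(1\otimes E_i)f\|\le C(\|f\|+\|Df\|)$ for every $i$.

Apply Proposition 3, with tolerance $\eta'$, to each of the finitely many weights of $Y$. Evaluate (4) on the vectors $f(w)$, for $w$ in a weight basis of $Y$. For $\lambda$ outside a finite set this gives
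$$\|f\|\le C\eta'(\|f\|+\|Df\|),$$
with $C$ independent of $\eta'$. Taking $\eta'$ small finishes the proof. ∎

## 7. Continuity in the spectral propinquity

We recall the part of Latrémolière's definition that we need [La1, La2].

A *metrical C\*-correspondence* is an $A$–$B$ C\*-correspondence with lower semicontinuous Leibniz Lip-norms $L_A,L_B$ and a densely defined norm $\mathsf N\ge\|\cdot\|$ with compact unit ball. These must satisfy
$$\mathsf N(a\xi)\le(\|a\|+L_A(a))\mathsf N(\xi)\quad(a=a^*),\qquad L_B(\langle\xi,\zeta\rangle)\le2\mathsf N(\xi)\mathsf N(\zeta). \tag{13}$$
A metric spectral triple gives one, with $B=\mathbb C$ and $\mathsf N(\xi)=\|\xi\|+\|D\xi\|$.

A *tunnel* between two triples is a metrical C\*-correspondence with morphisms onto both, such that their seminorms and norms are the quotients of those of the tunnel. Its *extent* is the largest Hausdorff distance between the state space of one of its two algebras and that of a corresponding quotient.

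Let $p,p'$ be the two module maps of a tunnel. The spectral propinquity is at most $\eta$ if some tunnel of extent at most $\eta$ has the following property. Every vector in the $\mathsf N$-unit ball of either triple can be matched with a vector in that of the other, so that each matched pair $\xi,\xi'$ satisfies
$$|\langle e^{itD}\xi,p\zeta\rangle-\langle e^{itD'}\xi',p'\zeta\rangle|\le\eta\qquad(|t|\le1/\eta,\ \mathsf N(\zeta)\le1). \tag{14}$$

*Proof of Theorem B(3).* Trivialise each Hermitian vector bundle $(\Omega_{q,\lambda})_q$ isometrically. This identifies all $\mathcal H_q$ with one Hilbert space $\mathcal H$, on which $D_q$ is block diagonal with continuous finite-dimensional blocks. Sections of $\mathcal B_q$ act strongly continuously on $\mathcal H$, because they are locally bounded and products of sections are sections.

Let $\mathcal E_q$ be the unit ball of $\mathsf N_q(\xi)=\|\xi\|+\|D_q\xi\|$. Projection onto finitely many blocks preserves $\mathcal E_q$. By Proposition 7, such projections approximate the identity on $\mathcal E_q$ uniformly for $q\in J$. Hence, as $q\to q_0$:

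* **(a)** $\mathcal E_q\to\mathcal E_{q_0}$ in Hausdorff distance;
* **(b)** $e^{itD_q}\to e^{itD_{q_0}}$ uniformly on the compact set $\mathcal E_{q_0}$ and for bounded $t$.

Fix $\eta>0$ and put $\delta=\eta/5$. Define $\mathsf T$ on $B_q\oplus B_{q_0}$ by (8), now using the full Lipschitz algebras. It is Leibniz and lower semicontinuous. By Theorem 4 and Proposition 5, for $q$ near $q_0$ it is a Lip-norm with the correct quotients. Taking convex combinations in the proof of Theorem 4(2) shows that every state of $B_q\oplus B_{q_0}$ is within $\delta$ of the state space of each summand.

We claim that for $q$ near $q_0$ and self-adjoint $a,b$,
$$\|a\xi'-b\xi'\|\le\eta\,\mathsf T(a,b)\,\mathsf N_{q_0}(\xi'). \tag{15}$$
Take sections $b^j$ forming a $\delta$-net as in Theorem 4(1). For $q$ near $q_0$ and all $j$,
$$\|\Psi_q(b^j_q)-\Psi_{q_0}(b^j_{q_0})\|\le\delta,\qquad\sup_{\xi'\in\mathcal E_{q_0}}\|(b_q^j-b_{q_0}^j)\xi'\|\le\delta.$$
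Suppose $\mathsf T(a,b)\le1$, and choose $j$ with $\|a-h(a)-b_q^j\|\le\delta$. Comparing in $\mathfrak C$ gives $\|b-h(a)-b_{q_0}^j\|\le3\delta$. Thus $\|a\xi'-b\xi'\|\le5\delta$ on $\mathcal E_{q_0}$, which proves (15).

Regard $\mathcal H\oplus\mathcal H$ as a $(B_q\oplus B_{q_0})$–$\mathbb C^2$ correspondence. Put
$$L_{\mathbb C^2}(z,z')=\frac{|z-z'|}\eta,\qquad\mathsf N(\xi,\xi')=\max\Big\{\mathsf N_q(\xi),\ \mathsf N_{q_0}(\xi'),\ \frac{\|\xi-\xi'\|}\eta\Big\}.$$
The unit ball of $\mathsf N$ is compact. The second inequality in (13) follows from the Cauchy–Schwarz inequality. The first holds for $\mathsf N_q$ and $\mathsf N_{q_0}$. For the remaining term it follows from (15) and
$$\|a\xi-b\xi'\|\le\|a\|\|\xi-\xi'\|+\|a\xi'-b\xi'\|.$$
By (a), the quotients of $\mathsf N$ are $\mathsf N_q$ and $\mathsf N_{q_0}$ for $q$ near $q_0$. So we have a tunnel of extent at most $\eta$.

Using (a), match $\xi\in\mathcal E_q$ with $\xi'\in\mathcal E_{q_0}$, and conversely, so that $\|\xi-\xi'\|\le\eta$. If $\mathsf N(\zeta,\zeta')\le1$, then
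$$|\langle e^{itD_q}\xi,\zeta\rangle-\langle e^{itD_{q_0}}\xi',\zeta'\rangle|\le\|\zeta-\zeta'\|+\|\xi-\xi'\|+\|(e^{itD_q}-e^{itD_{q_0}})\xi'\|.$$
By (b), this is at most $3\eta$ for $|t|\le1/\eta$ and $q$ near $q_0$. So (14) holds with $3\eta$ in place of $\eta$, and the spectral propinquity is at most $3\eta$. ∎
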